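\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\la}{\lessapprox}
\newcommand{\ve}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title[The planar cubic Schr\"odinger equation]{Global solutions of the planar cubic Schr\"odinger equation for data with subquadratic energy growth}
\author{Claude}
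\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Schr\"odinger equation has no maximal speed. When the total energy is infinite, energy could therefore arrive from infinity in finite time, even for a defocusing nonlinearity.

We prove that this does not happen for the defocusing cubic equation on $\RR^2$ if the datum is smooth and bounded and its energy in balls of radius $R$ is $O(R^\theta)$ for some $\theta<2$. The solution is global and all its derivatives grow at most polynomially in time. No smallness, periodicity or decay at infinity is assumed. The endpoint $\theta=2$, which would cover every smooth bounded datum, remains open.

The proof rests on a speed limit that does not involve the mass: up to arbitrarily small powers, local energy $E$ only excites frequencies of size $\sqrt E$.
\end{abstract}

\keywords{Nonlinear Schr\"odinger equation, infinite energy, speed of propagation, resonance, normal form, Morawetz estimate.}
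\subjclass[2020]{35Q55, 35A01, 35B45}
\maketitle

\section{Introduction}

A basic problem for extended systems is to construct the dynamics when the total energy is infinite. For classical particles in the plane, Fritz and Dobrushin \cite{FD} used the fact that a particle in a region of energy $E$ has speed $O(\sqrt E)$.

We consider the same problem for
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0,\qquad x\in\RR^2 .
\end{equation}
Here there is no smallest particle. A wave of very small mass can carry a fixed amount of energy at any speed, and the nonlinearity may create such waves.

On the line, Dodson, Soffer and Spencer studied bounded data in \cite{DSS1}, leaving global existence open. Global solutions for smooth data in $L^p$, $p<\infty$, and in related modulation spaces were obtained in \cite{DSS2,Sch1}. Recently Klaus \cite{Kla} and Kotani, Wang, Xu and Zhang \cite{KWXZ} treated general smooth bounded data on the line, using complete integrability.

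In the plane integrability is not available. Global solutions are known for finite mass \cite{Dod}, for finite energy on a torus or a cylinder \cite{Bou,TT}, and for finite energy relative to a constant state \cite{Ger}. See \cite{BCO} for decaying data of infinite mass, and \cite{Sch2} for the local theory of quasi-periodic data. These global results rest on a finite conserved or almost conserved integral. Our purpose is to treat large data that have no such integral and are not perturbations of a known solution.

\subsection{Energy growth}
Let $C_b^\infty$ be the space of functions on $\RR^2$ that are bounded together with all their derivatives. Put
\[
e(f)=|\nabla f|^2+\tfrac12|f|^4,\qquad E(f,R)=\sup_{x}\int_{B(x,R)}e(f).
\]

\begin{definition}
A function $f$ has energy growth of order $\theta$ if $E(f,R)\le CR^\theta$ for all $R\ge1$.
\end{definition}

Every element of $C_b^\infty$ has energy growth of order $2$. Theorem \ref{main} gives global existence for every smaller order. The reason for this range is that frequency $N$ travels a distance $N$ in unit time, and the energy $N^\theta$ within that distance is too small to excite frequency $N$.

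\subsection{Resonant interactions}
A fast wave is deflected by the force $\nabla|u|^2$. The main difficulty is the resonant part $\bar\ell\,\nabla w$ of this force, where $\ell$ has very low frequency and $w$ is transversal to the fast wave. The usual bilinear estimate controls it in terms of the mass of $\ell$, which is huge.

We use instead that a wave can only focus at a point if it contains many directions, and most of those directions meet little energy afterwards. This gives Proposition \ref{transversal}, our main new estimate. It is close in spirit to the two-ends argument in the Kakeya problem \cite{Wol}, and one step is an induction on scales of the kind used in \cite{Gut}.

We also use a normal form \cite{Sha} and the interaction Morawetz identity of \cite{CGT,PV}. The use of density-flux identities to get long time bilinear estimates is developed in \cite{IT}. Our final recursion in frequency is modelled on the long time Strichartz estimates of \cite{Dod}.

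\subsection{Preliminaries}
We write $\cL=i\partial_t+\Delta$ and $F(u)=|u|^2u$. The multiplier $P_{\le N}$ has the usual smooth radial symbol, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$, and $P_{>N}=1-P_{\le N}$. We write $f=\sum_{k\in\ZZ^2}f_k$ for a smooth decomposition with $\hat f_k$ supported in $B(k,1)$.

The norms $\|f\|_{(s)}=\sum_k\langle k\rangle^s\|f_k\|_\infty$ satisfy
\[
\|f\|_{C^s}\lesssim\|f\|_{(s)}\lesssim\|f\|_{C^{s+3}},\qquad
\|fg\|_{(s)}\lesssim\|f\|_{(s)}\|g\|_{(0)}+\|f\|_{(0)}\|g\|_{(s)},
\]
and $e^{it\Delta}$ is bounded in each of them, locally uniformly in $t$. Picard iteration and Gronwall's inequality give the following standard result; see \cite{BO}.

\begin{lemma}\label{local}
For $u_0\in C_b^\infty$, equation \eqref{nls} has a unique maximal solution in $C([0,T^*);C_b^\infty)$, which depends continuously on $u_0$. If $T^*<\infty$, then $\|u(t)\|_{C^3}$ is unbounded.
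\end{lemma}

Let $\bj(f)=2\im(\bar f\nabla f)$ and $\bq(f)=\bj(\partial_1f)+\bj(\partial_2f)+|f|^2\bj(f)$. For smooth $v$, with $H=\cL v-F(v)$, we have
\begin{align}
\partial_t|v|^2+\dv\bj(v)&=2\im(\bar v\,\cL v),\label{mass}\\
\partial_te(v)+\dv\bq(v)&=2\im(\nabla\bar v\cdot\nabla H+|v|^2\bar vH).\label{energy}
\end{align}

Fix an even function $\kappa\approx\langle x\rangle^{-4}$ of integral one, with $|\nabla\kappa|\lesssim\kappa$ and $\hat\kappa$ supported in $B(0,1)$. Put $\kappa_r=r^{-2}\kappa(\cdot/r)$. If $\hat f$ is supported in $B(\xi,M)$, $Mr\gtrsim1$ and $p\in\{2,4\}$, then
\begin{equation}\label{bern}
\kappa_r*|(\nabla-i\xi)f|^p\lesssim M^p\kappa_r*|f|^p,\qquad |f|^p\lesssim(Mr)^2\kappa_r*|f|^p .
\end{equation}
Indeed, $f$ is reproduced by a kernel decaying rapidly at scale $1/M$, and $\kappa_r(x+y)\lesssim\langle y/r\rangle^4\kappa_r(x)$. For the same reason $P_{\le M}$ is bounded in these weighted norms. By H\"older's inequality,
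\begin{equation}\label{speed}
\begin{aligned}
\kappa_r*\big|\bj(f)-2\xi|f|^2\big|&\lesssim M\,\kappa_r*|f|^2,\\
\kappa_r*|\bq(f)|&\lesssim M\,\kappa_r*e(f)\quad\text{if }\xi=0 .
\end{aligned}
\end{equation}

\subsection{Organization of this paper}
In Section \ref{sec global} we state the global existence theorem and the speed limit, deduce the first from the second, and give examples. Section \ref{sec linear} contains the linear estimates. In Section \ref{sec nonlinear} we construct a resonant normal form and prove the speed limit by a finite iteration.

\section{Global existence and speed of propagation}\label{sec global}

\begin{theorem}\label{main}
Let $u_0\in C_b^\infty$ have energy growth of order $\theta\in[0,2)$. Then \eqref{nls} has a unique global solution $u\in C(\RR;C_b^\infty)$. For every $p>\theta/(2-\theta)$ and $n\ge0$ there is $C$ such that
\[
\|\nabla^nu(t)\|_\infty\le C\langle t\rangle^{(n+1)p},\qquad
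E(u(t),R)\le CR^\theta\quad\text{for }R\ge C\langle t\rangle^{1+p}.
\]
\end{theorem}

The speed limit is stated in units where the frequencies of the datum are essentially at most $1$.

\begin{theorem}\label{limit}
There is an absolute constant $C_0$ with the following property. For every $\sigma\in(0,1)$ there is $\eta\in(0,1)$, and then for every $K\ge C_0$ there are $\Lambda$ and $L_0$, such that the following holds. Let
\[
L\ge L_0,\qquad\delta=L^{-\sigma},\qquad\lambda=L^\eta,\qquad L^{-K}\le\ve\le L^{-C_0}.
\]
Let $u\in C([0,T];C_b^\infty)$ solve \eqref{nls}, with $T\le\delta L$. Assume that, for $0\le t\le T$,
\begin{equation}\label{hyp}
E(u(t),L)\le\delta,\qquad\|P_{>1}u(0)\|_\infty\le\ve,\qquad\|P_{>\lambda}u(t)\|_\infty\le\ve .
\end{equation}
Then $\|P_{>\Lambda}u(t)\|_\infty\le L^{C_0}\ve$ for $0\le t\le T$.
\end{theorem}

Note that $\Lambda$ does not depend on $L$. The smallness assumed above the large frequency $\lambda$ is recovered above a fixed frequency.

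\subsection{Proof of Theorem \ref{main}}
By time reversal it suffices to treat $t\ge0$. Define $\beta>0$ by $\theta/p=2-\theta-4\beta$, and put $C_1=2+\beta+1/p$ and $\sigma=\beta/C_1$. Take $\eta$ from Theorem \ref{limit}, choose
\[
s\ge\max\{n+4,\ 1+C_1,\ (C_0+1)/\eta\},\qquad K=2s+1,
\]
and take the corresponding $\Lambda$. Given $T\ge1$, let $M_0=C_*T^p$, where $C_*$ is large and independent of $T$. Suppose that on an interval $[0,T']$, with $T'\le T$ and $T'<T^*$,
\begin{equation}\label{boot}
\|P_{>M}u(t)\|_\infty\le M^{-s}\qquad\text{for all }M\ge M_0 .
\end{equation}
We show that the same bound then holds with a factor $1/2$.

Let $M\ge M_0$ and $R=TM\le M^{C_1}$. Splitting $u$ at frequency $M$, we obtain from \eqref{bern} and \eqref{boot}
\[
\kappa_R*|\bq(u)|\lesssim M\big(\kappa_R*e(u)+M^{2-2s}\big).
\]
By \eqref{energy}, $|\partial_t\kappa_R*e(u)|\lesssim T^{-1}(\kappa_R*e(u)+R^{-2})$. Since $\kappa_R*e(u_0)\lesssim R^{\theta-2}$, Gronwall's inequality gives
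\begin{equation}\label{growth}
E(u(t),R)\le CR^\theta\qquad\text{for }R\ge TM_0,
\end{equation}
with $C$ independent of $T$ and $C_*$.

Now let $N\ge M_0/\Lambda$. For $C_*$ large, $N$ is large and $T\le N^{1/p}$. Put $L=TN^{2+\beta}\le N^{C_1}$, so that $\delta\ge N^{-\beta}$. The solution $N^{-1}u(t/N^2,x/N)$ is defined for a time $T'N^2\le\delta L$. By \eqref{growth}, its energy in any ball of radius $L$ is at most
\[
CN^{-2}(TN^{1+\beta})^\theta\le CN^{-2\beta}\le\delta .
\]
Take $\ve=N^{-1}(\lambda N)^{-s}$, which lies in $[L^{-K},L^{-C_0}]$. The second condition in \eqref{hyp} holds because $u_0\in C_b^\infty$ and $\lambda\le N^{C_1}$. The third is \eqref{boot}. Theorem \ref{limit} gives
\[
\|P_{>\Lambda N}u(t)\|_\infty\le L^{C_0}(\lambda N)^{-s}\le L^{-1}N^{-s}\le\tfrac12(\Lambda N)^{-s}.
\]

The bound \eqref{boot} holds with a factor $1/2$ at $t=0$. By continuity, \eqref{boot} and \eqref{growth} hold for all $t\le T$ with $t<T^*$. Bernstein's inequality gives
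\[
\|P_{\le M_0}u\|_\infty\lesssim M_0^{1/2}(TM_0)^{\theta/4}\lesssim M_0 .
\]
Hence $\|\nabla^ku\|_\infty\lesssim M_0^{k+1}$ for $k<s$. Lemma \ref{local} shows that $T^*>T$, and the stated estimates follow. \qed

\subsection{Examples}
Let $g\in C_b^\infty$ be arbitrary, for instance a large quasi-periodic function, and let $0<a<1/2$. Then $u_0=\langle x_2\rangle^{-a}g(x)$ has energy growth of order $2-2a$. So an arbitrarily small power of decay in a single direction is enough for global existence.

Next let $u_0=\sum_{y\in\Gamma}\phi_y(x-y)$, where the $\phi_y$ form a bounded family in $C_c^\infty(B(0,1))$ and $\Gamma$ has $O(R^\theta)$ points in every ball of radius $R\ge1$. Theorem \ref{main} applies whenever $\theta<2$. An example is the infinite discrete Sierpi\'nski carpet, with $\theta=\log8/\log3$.

\begin{remark}
For $\theta=2$ the rescaled energy in the proof above is not small. We prove no global result in that case. In particular, quasi-periodic data without the factor $\langle x_2\rangle^{-a}$ are not covered.
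\end{remark}

\section{Estimates for forced linear waves}\label{sec linear}

\subsection{The total impulse}
From now on $L$ is large and $\lambda=L^\eta$. We write $X\la Y$ if $X\le C'\lambda^CY$, where $C$ is absolute and $C'$ is independent of $L$. Thus $\log L\la1$. A function is \emph{band-limited} if its spatial frequencies are $\la1$. We put
\[
[f]_r(x)=\Big(\frac1{\pi r^2}\int_{B(x,r)}|f|^2\Big)^{1/2}.
\]

On band-limited functions, a linear or multilinear multiplier whose symbol has bounded derivatives has a kernel bounded by $C_n\lambda^C\langle\cdot\rangle^{-n}$ for every $n$. The same holds for $\nabla$. So for $r\ge\lambda$ these operators obey H\"older's inequality from $B(x,2r)$ to $B(x,r)$, up to a factor $\la1$ and tails $O(L^{-n})$. We do not display the tails. In particular,
\begin{equation}\label{sup}
\sup_{B(x,r)}|f|\la r[f]_{2r}(x).
\end{equation}

Let $I$ be an interval with $|I|\la L$, and let $v\in C^1(I;L^2)$ be band-limited. A real constant potential exerts no force, so we define
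\begin{align*}
\cF_r(v)&=\frac1r\int_I\!\int[v]_r\inf_{c\in[-1,1]}[\cL v-cv]_r\,dx\,dt,\\
\cF(v)&=\|\cL v\|^2_{L^2(I\times\RR^2)}+\sum_{1\le r\le L^{1/2},\ r\text{ dyadic}}\cF_r(v),\\
\cN(v)&=\sup_{t\in I}\|v(t)\|_2^2+\cF(v).
\end{align*}
The infimum is taken separately for each $(t,x)$, and $\cF$ is additive in $I$. By \eqref{mass},
\begin{equation}\label{massvar}
\cN(v)\lesssim\|v(t_0)\|_2^2+\cF(v)\qquad\text{for any }t_0\in I .
\end{equation}

We have $\cF_r\le(r'/r)^3\cF_{r'}$ for $r\le r'$, and $\cF_r\lesssim r^{-1}|I|^{1/2}\cN$ by the Cauchy--Schwarz inequality. Hence $\cF_r\la\cN$ for all $r\ge1$. It follows that $\cN$ grows by a factor $\la1$ under the linear multipliers above, and under $v\mapsto v(t/V^2,x/V)$ for $1\le V\la1$. It is invariant under rotations and Galilean transformations.

\subsection{Self-interaction}

\begin{proposition}\label{self}
Let $r\ge1$ and $m=[v]_r^2(x)$, regarded as a constant on $B(x,r)$. Then
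\[
\int_I\|v\|_\infty^4\,dt+\frac1r\int_I\!\int\big[(|v|^2-m)v\big]_r[v]_r\,dx\,dt\la\cN(v)^2 .
\]
\end{proposition}

\noindent\textbf{Proof.}
Put $\rho=|v|^2$ and $G=\cL v$. For $B\subset\RR^2$ let
\[
\cM_B=\int_B\!\int_{\RR^2}\frac{\rho(y)\,\big|\nabla|v|(x)\wedge(x-y)\big|^2+|\rho(x)-\rho(y)|^2}{|x-y|^3}\,dy\,dx .
\]
Besides \eqref{mass} we have the momentum identity
\[
\partial_t\bj_a+\partial_b\big(4\partial_a|v|\,\partial_b|v|+\bj_a\bj_b/\rho-\partial_a\partial_b\rho\big)=2\re(G\partial_a\bar v-\bar v\partial_aG).
\]
The right sides of both identities are unchanged when $G$ is replaced by $G-cv$ with $c$ a real constant. Averaging on balls of radius $\lambda$, we see that their $L^1(I\times\RR^2)$ norms are $\la\cN(v)$.

As in \cite{CGT,PV}, differentiate $\iint\frac{x-y}{|x-y|}\cdot\bj(x)\rho(y)\,dx\,dy$, whose modulus is $\la\cN(v)^2$. The terms quadratic in $\bj$ are nonnegative after symmetrization, because $|x|$ is convex. The term with $\nabla|v|$ gives four times the first part of $\cM_{\RR^2}$. The term with $\partial_a\partial_b\rho$ gives a positive multiple of $\|\rho\|_{\dot H^{1/2}}^2$, hence of the second part. Therefore
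\[
\int_I\cM_{\RR^2}\,dt\la\cN(v)^2 .
\]
Since $\|\rho\|_\infty\la\|\rho\|_4\lesssim\|\rho\|_{\dot H^{1/2}}$, the first bound follows.

Let $B=B(x_0,r)$ and $\omega=(|B|^{-1}\int_B|\rho-m|^4)^{1/4}$. By H\"older's inequality, $[(\rho-m)v]_r[v]_r\le\omega(m+\omega)$. The second bound will follow by integrating in $x_0$ the inequality
\begin{equation}\label{flat}
r\omega(m+\omega)\lesssim\cM_B .
\end{equation}
The fractional Sobolev--Poincar\'e inequality gives $r\omega^2\lesssim\cM_B$. So we may assume $\omega<m/10$. Then $\rho\ge3m/4$ on at least half of $B$.

Put $d=\|\nabla|v|\|_{L^2(B)}$. The Sobolev--Poincar\'e inequality for $|v|$ in $L^8(B)$ gives $\omega\lesssim\sqrt m\,d+d^2$. Since $\omega\le m$, this implies $\omega\lesssim\sqrt m\,d$.

Let $R$ be the largest of the radii $r,2r,4r,\dots$ such that $\rho\ge m/2$ on at least half of $B(x_0,R)$. It exists since $\rho\in L^1$. For $x\in B$, the set where $\rho\ge m/2$ in $B(x_0,R)$ still has area $\gtrsim R^2$ after we remove a narrow double cone with vertex $x$ and axis $\nabla|v|(x)$. So the first part of $\cM_B$ is $\gtrsim mRd^2$. Also $\rho<m/2$ on half of $B(x_0,2R)$, so the second part is $\gtrsim m^2r^2/R$. The geometric mean of these bounds is $rm^{3/2}d\gtrsim rm\omega$. This proves \eqref{flat}. \qed

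\subsection{Transport along curves}

\begin{lemma}\label{transport}
Let $n\ge0$ satisfy $\partial_tn+\dv(nX)=S$ on $I=[t_0,t_1]$, where $X$ is bounded, measurable, and Lipschitz in $x$. Put $\mathfrak m=\|n(t_0)\|_1+\|S\|_{L^1(I\times\RR^2)}$.
\begin{enumerate}
\item[(a)] There is a measure $\mu$ of mass at most $\mathfrak m$ on the integral curves of $X$ such that $n(t)\,dx\le\mu_t$. Here $\mu_t$ is the image of $\mu$ under $\gamma\mapsto\gamma(t)$.
\item[(b)] Let $g$ be bounded and real, with $\int_{I'}g(t,\gamma(t))\,dt\le c_g$ for all integral curves $\gamma$ and all intervals $I'\subset I$. Then $\iint gn\le c_g\mathfrak m$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.}
Let $\gamma_y$ be the curve starting at $y$, and let $n_y(t)=n(t,\gamma_y(t))\det\partial_y\gamma_y(t)$. Then
\[
\int\big(n_y(t_0)+\operatorname{Var}_In_y\big)\,dy=\mathfrak m .
\]
For (a) take $d\mu=\sup_tn_y(t)\,dy$. For (b) write $n_y=\int_0^\infty1_{\{n_y>a\}}\,da$. The number of component intervals of $\{n_y>a\}$, integrated in $a$, is at most $n_y(t_0)+\operatorname{Var}_In_y$. \qed

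We apply this to $n=\kappa_r*|f|^2$ and to cutoffs of $\kappa*e(f)$. The velocity is the quotient of the mollified flux by the mollified density. By \eqref{speed} it is Lipschitz in $x$ and equals $2\xi+O(M)$. At times when $f$ vanishes identically we set it equal to $2\xi$.

Given a probability measure $\mu$ on curves, put
\[
\cE(t,x)=\frac1L+\int\frac{d\mu(\gamma)}{\langle x-\gamma(t)\rangle}.
\]
For $r\ge1$, elementary properties of $\langle x\rangle^{-1}$ give
\begin{equation}\label{weight}
\cE(t,y)\lesssim\langle x-y\rangle\cE(t,x),\qquad\kappa_r*\cE\lesssim\cE,\qquad\mu_t(B(x,r))\lesssim r\cE(t,x).
\end{equation}

\begin{proposition}\label{transversal}
There is an integer $b=b(\eta)$ with the following property. Let $V=2|\xi_0-\zeta|$ satisfy $1\le V\la1$. Assume that $\hat v$ is supported in $B(\xi_0,V/b)$, and that $|\dot\gamma-2\zeta|\le V/b$ for $\mu$-almost every curve. Then, for all $r\ge1$,
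\[
\int_I\!\int\Big(\cE+\cE^{-1/3}\,\frac{\mu_t(B(x,r))}{r^2}\Big)[v]_r^2\,dx\,dt\la\cN(v).
\]
\end{proposition}

Without the large factor $\cE^{-1/3}$, the second term would be the usual bilinear estimate.

After a Galilean transformation, a rotation and a dilation, we may assume
\[
2\xi_0=(1,0),\qquad\operatorname{supp}\hat v\subset B(\xi_0,1/b),\qquad|\dot\gamma|\le1/b,\qquad b\ge1000 .
\]
We extend the curves to all times as constants. Extending $v$ as a free wave, which does not change $\cN(v)$, we may also assume $|I|\ge L$. We first need a trace estimate for free waves.

\subsection{A weighted trace estimate}
Let $\tau_0$ be the square of side $1/100$ centred at $\xi_0$. Divide it repeatedly into $b^2$ equal squares. Those of generation $i$ have side $1/r_i$, where $r_i=100b^i$. Fix $r=r_n\le L$ with $n\ge1$, and call the squares of generation $n$ \emph{leaves}.

For each leaf $\tau$, with centre $\xi_\tau$, let $P_\tau$ be a smooth multiplier supported in the concentric double $2\tau$. We take the symbols to be translates of one bump, with sum $1$ on $B(\xi_0,1/b)$. Bessel's inequality gives, for every $k$,
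\begin{equation}\label{bessel}
\sum_\tau|P_\tau f|^2\le C_k\,r^{-2}\langle\cdot/r\rangle^{-k}*|f|^2 .
\end{equation}
A \emph{graph} means a set $\{\xi_2=g(\xi_1)\}$ with $g$ $1$-Lipschitz.

\begin{lemma}\label{trace}
Let $b$ be large in terms of $\eta$. Let $\nu$ be a finite measure on graphs, and assume that $p(\tau)=\nu\{\text{graphs meeting }\tau\}$ is positive for every leaf. If $\hat f$ is supported in $B(\xi_0,1/b)$, $|\dot\gamma|\le1/b$ and $|\gamma(t_0)-x_0|\le3r$, then
\[
\int_{|t-t_0|\le2r}\big|e^{i(t-t_0)\Delta}f(\gamma(t))\big|^2dt\la r\|\nu\|\sum_{\text{leaves }\tau}\frac{\kappa_r*|P_\tau f|^2(x_0)}{p(\tau)} .
\]
\end{lemma}

\noindent\textbf{Proof.}
For a square $\tau$ of generation $i$, define $p(\tau)$ in the same way. Let $z_\tau$ be the sum of $e^{i(t-t_0)\Delta}P_{\tau'}f$ over the leaves $\tau'\subset\tau$. Its frequencies lie in $2\tau$. Put
\[
W_i=\Big\langle\frac{t-t_0}r\Big\rangle^{-20}\kappa_{r_i}(x-\gamma(t)),\qquad\Xi(\tau)=\iint|z_\tau|^2W_i\,dx\,dt .
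\]

Group the children $\tau'$ of $\tau$ into shells, according to the integer part of $r_{i+1}|\xi_{\tau'}|^2$. The time frequencies of a shell lie in an interval of length $O(1/r_{i+1})$, and these intervals have bounded overlap. Since $|\dot\gamma|\le1/b$,
\[
W_i(t+s,x)\lesssim\langle s/r_{i+1}\rangle^{24}W_i(t,x).
\]
So $W_i$ is comparable to its convolution in time with $r_{i+1}^{-1}|\phi(\cdot/r_{i+1})|^2$, for a fixed $\phi\ne0$ with $\hat\phi\in C_c^\infty$. By Plancherel's theorem in $t$, the shells are almost orthogonal in $L^2(W_i)$.

Along a graph in $\tau_0$, the derivative of $|\xi|^2$ with respect to $\xi_1$ is at least $1/2$. Hence a graph meets $O(1)$ children in each shell, and $\sum p(\tau')\lesssim p(\tau)$ over a shell. Also $\kappa_{r_i}*|z_{\tau'}|^2\lesssim\kappa_{r_{i+1}}*|z_{\tau'}|^2$ by \eqref{bern}. The Cauchy--Schwarz inequality within each shell now gives
\[
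\frac{\Xi(\tau)}{p(\tau)}\le C\sum_{\text{children }\tau'}\frac{\Xi(\tau')}{p(\tau')},
\]
with $C$ independent of $b$. We iterate this $n$ times. The loss is $C^n\le L^{\log C/\log b}\le\lambda$ for $b$ large.

The integral in the lemma is $\lesssim\Xi(\tau_0)$ by \eqref{bern}. For a leaf $\tau$, the propagator $e^{is\Delta}$ acts on frequencies in $2\tau$ by a kernel bounded by $Cr^{-2}\langle s/r\rangle^5\langle x/r\rangle^{-5}$. Thus
\[
\kappa_r*|z_\tau(t)|^2(\gamma(t))\lesssim\Big\langle\frac{t-t_0}r\Big\rangle^{14}\kappa_r*|P_\tau f|^2(x_0),
\]
and $\Xi(\tau)\lesssim r\,\kappa_r*|P_\tau f|^2(x_0)$. \qed

\subsection{Proof of Proposition \ref{transversal}}
It suffices to prove
\begin{equation}\label{two}
\int_I\!\int\cE|v|^2\la\cN(v),\qquad\int d\mu(\gamma)\int_I(\cE^{-1/3}|v|^2)(t,\gamma(t))\,dt\la\cN(v).
\end{equation}
Indeed, the first term of the proposition then follows from \eqref{weight}. For the second, apply \eqref{two} to the curves $\gamma+y$, with $y$ uniformly distributed in $B(0,2r)$. On $B(x,r)$ their density is $\gtrsim r^{-2}\mu_t(B(x,r))$, and their function $\cE$ is $\lesssim\cE(t,x)$ by \eqref{weight}.

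The density $\kappa_b*|v|^2$ has velocity $(1,0)+O(1/b)$, and its source has $L^1$ norm $\lesssim\cN(v)$. Along its integral curves $\int_I\cE\,dt\la1$. Since $\cE\la\kappa_b*\cE$, Lemma \ref{transport}(b) gives the first bound in \eqref{two}.

We have $\cE^{-1/3}\la\cE+\sum r1_{\{\cE\le r^{-3}\}}$, where $r$ runs over the numbers $r_n$ in $[\lambda,L^{1/3}]$. Fix such an $r$. Partition $I\times\RR^2$ into boxes $Q$, each the product of an interval of length between $r$ and $2r$ and a square of side $r$. Keep only the boxes containing a point $(t_Q,x_Q)$ with $\cE\le r^{-3}$. It remains to show that
\begin{equation}\label{goal}
r\sum_Q\int d\mu(\gamma)\int(1_Q|v|^2)(t,\gamma(t))\,dt\la\cN(v).
\end{equation}

\smallskip\noindent\emph{Step 1: weights on the directions.}
Fix $Q$ and put $d_\gamma=r+|\gamma(t_Q)-x_Q|$. Then
\begin{equation}\label{far}
\int d_\gamma^{-1}\,d\mu\lesssim r^{-3}.
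\end{equation}
Call $\gamma$ \emph{near} if $\mu\{\gamma':d_{\gamma'}\le d_\gamma\}\le\lambda/r$. The near curves have measure at most $\lambda/r$. For a large absolute constant $C_2$, let $\Sigma_\gamma$ be the set of $\xi\in\tau_0$ such that, for some $s$,
\[
|x_Q+2\xi(s-t_Q)-\gamma(s)|\le C_2(r+d_\gamma/r).
\]
We claim that any $\xi,\xi'\in\Sigma_\gamma$ satisfy
\begin{equation}\label{cone}
|\xi_2-\xi_2'|\le|\xi_1-\xi_1'|+C(r/d_\gamma+1/r).
\end{equation}
This is trivial if $d_\gamma\lesssim r$. Otherwise the corresponding times $s,s'$ satisfy $|s-t_Q|\gtrsim d_\gamma$ and
\[
2(\xi-\xi')(s-t_Q)=\big\{2\xi'(s'-s)+\gamma(s)-\gamma(s')\big\}+O(r+d_\gamma/r).
\]
The vector in braces lies in the cone $|x_2|\le|x_1|$, which proves \eqref{cone}.

By \eqref{cone}, a nonempty $\Sigma_\gamma$ lies within $C(r/d_\gamma+1/r)$ of the graph of
\[
g(\xi_1)=\inf_{\xi'\in\Sigma_\gamma}(\xi_2'+|\xi_1-\xi_1'|).
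\]
Choose $O(1+r^2/d_\gamma)$ vertical translates of this graph so that every leaf with centre in $\Sigma_\gamma$ meets one of them. Define $\nu$ by giving these translates the weight $r\,d\mu(\gamma)$ for each near $\gamma$, and adding one horizontal line of weight $1/r$ for each row of leaves. By \eqref{far}, $\|\nu\|\lesssim\lambda$. The associated weights satisfy
\begin{equation}\label{p}
p_Q(\tau)\ge\frac1r+r\,\mu\{\gamma\text{ near}:\xi_\tau\in\Sigma_\gamma\}.
\end{equation}

\smallskip\noindent\emph{Step 2: the local estimate.}
Put $G=\cL v$, $n_\tau=\kappa_r*|P_\tau v|^2$ and
\[
\varphi(t,x)=r^{-1}\mu_t(B(x,3r))\lesssim\cE(t,x).
\]
Let $\gamma$ meet $Q$, and let $(t_0,x_0)\in Q$. Apply Lemma \ref{trace} to both terms of Duhamel's formula starting at $t_0$. For the integral term use Minkowski's inequality, $p_Q\ge1/r$ and \eqref{bessel}. With $I_Q$ the time interval of $Q$, we obtain
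\[
\int(1_Q|v|^2)(t,\gamma(t))\,dt\la r\sum_\tau\frac{n_\tau(t_0,x_0)}{p_Q(\tau)}+r^3\int_{I_Q}\kappa_r*|G|^2(s,x_0)\,ds .
\]
The curves meeting $Q$ have measure at most $r\inf_Q\varphi\lesssim r^{-2}$. Averaging over $(t_0,x_0)\in Q$, we see that the left side of \eqref{goal} is
\begin{equation}\label{reduced}
\la\sum_\tau\sum_Q\iint_Q\frac{\varphi\,n_\tau}{p_Q(\tau)}+\|G\|_{L^2(I\times\RR^2)}^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: a monotone quantity.}
Let $\beta$ be an integral curve of the velocity of $n_\tau$, so that $|\dot\beta-2\xi_\tau|\lesssim1/r$. Evaluate $\varphi$ and $\cE$ along $\beta$, and put
\[
\Psi(t)=\frac1r+r\int_t^{\sup I}\varphi(s)\exp\Big(-r\int_t^s\cE\Big)ds .
\]
Then $1/r\le\Psi\lesssim1$ and $\dot\Psi\le-r\varphi+r\cE\Psi$. Hence, for every interval $I'\subset I$,
\begin{equation}\label{log}
\int_{I'}\Big(\frac\varphi\Psi-\cE\Big)dt\le\frac{C\log r}r .
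\end{equation}

We claim that $\Psi(t)\lesssim p_Q(\tau)$ whenever $(t,\beta(t))\in Q$. A curve $\gamma$ contributes to $\Psi(t)$ only if $|\beta(s)-\gamma(s)|\le3r$ for some $s\ge t$. By transversality these times form a set of measure $O(r)$, and $s-t\lesssim d_\gamma$. Thus $\xi_\tau\in\Sigma_\gamma$ if $C_2$ is large. By \eqref{p}, the near curves contribute $\lesssim p_Q(\tau)$.

If $\gamma$ is not near, then $d_\gamma\gtrsim\lambda r^2$ by \eqref{far}, so $s-t\approx d_\gamma$. During $[t,s]$, every curve $\gamma'$ with $d_{\gamma'}\le d_\gamma$ stays within $Cd_\gamma$ of $\beta$. These curves have measure greater than $\lambda/r$, so $r\int_t^s\cE\gtrsim\lambda$. The curves that are not near therefore contribute at most $Cre^{-c\lambda}\le1/r$. This proves the claim.

\smallskip\noindent\emph{Step 4: conclusion.}
The source of $n_\tau$ is $S_\tau=2\kappa_r*\im(\overline{P_\tau v}\,P_\tau G)$. On each ball of radius $\lambda r$ we may replace $G$ by $G-cv$ inside the imaginary part. By \eqref{bessel},
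\[
\sum_\tau\|S_\tau\|_{L^1(I\times\RR^2)}\lesssim\lambda r\,\cF_{2\lambda r}(v)+\cN(v)\la r\,\cN(v).
\]
By Step 3, Lemma \ref{transport}(b) applies to $n_\tau$ and $g=c\sum_Q1_Q\varphi/p_Q(\tau)-\cE$, with $c>0$ small and $c_g=Cr^{-1}\log r$. Summing over $\tau$ gives
\[
\sum_\tau\sum_Q\iint_Q\frac{\varphi\,n_\tau}{p_Q(\tau)}\la\iint\cE\sum_\tau n_\tau+\cN(v)\la\cN(v).
\]
The last step uses \eqref{bessel}, \eqref{weight} and the first bound in \eqref{two}. Together with \eqref{reduced}, this proves \eqref{goal}. \qed

\section{Proof of the speed limit}\label{sec nonlinear}

We take $\eta$ to be a small absolute multiple of $\sigma$, so that all losses hidden in $\la$ are at most $\delta^{-1/8}$ for large $L$. We then fix $b$ as in Proposition \ref{transversal}, an integer $k_0\ge4K/\sigma$, and a constant $D$ that is large in terms of $b$ and $k_0$. The iteration has finitely many steps $0\le j\le j_2$, where $j_2$ depends only on $\sigma$ and $K$. Finally, $L$ is large in terms of all these constants.

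By translation invariance it suffices to estimate $P_{>\Lambda}u$ at $x=0$. We replace $u$ by $P_{\le10\lambda}u$, which changes it by $O(\ve)$. Then \eqref{hyp} still holds up to constants, $u$ is band-limited, and
\begin{equation}\label{approx}
\cL u=F(u)+O(\ve),\qquad\|u\|_\infty\la\delta^{1/4}.
\end{equation}
The error is band-limited, and the last bound is Bernstein's inequality.

\subsection{Resonant normal form}
Put $N_j=D^{3j+3}$ and $U_j=P_{\le DN_j}u$ for $j\ge-1$. In passing from $j$ to $j+1$ we abbreviate
\[
N=N_j,\qquad\ell=U_j,\qquad v=u-\ell,\qquad N_*=D^2N,\qquad\Pi=P_{>D^3N}.
\]
Since $\Pi F(\ell)=0$,
\[
\Pi F(u)=\Pi\big(F(v)+2|\ell|^2v+2\ell|v|^2+\bar\ell v^2+\ell^2\bar v\big).
\]
For a product $f_1\bar f_2f_3$ with frequencies $\xi_1,\xi_2,\xi_3$, the resonance function is
\[
\Phi=|\xi_1-\xi_2+\xi_3|^2-|\xi_1|^2+|\xi_2|^2-|\xi_3|^2=2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2).
\]
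On the support of the symbol of
\begin{equation}\label{nonres}
\Pi(\ell^2\bar v)+\sum_{|k_1-k_2|\le D^3N/4}\Pi(\bar\ell\,v_{k_1}v_{k_2})
\end{equation}
we have $\Phi\gtrsim\max|\xi_i|^2\ge1$. Let $B_{j+1}(u)$ be the cubic expression obtained by dividing that symbol by $\Phi$. The new symbol has bounded derivatives.

Put $y_{j+1}=\Pi u+B_{j+1}(u)$. In $\cL y_{j+1}$ the terms \eqref{nonres} cancel, and
\begin{equation}\label{nf}
\cL y_{j+1}=\Pi\big(F(v)+2|\ell|^2v\big)+\mathcal R_3+\mathcal R_5+O(\lambda^C\ve).
\end{equation}
Here $\mathcal R_3$ is a sum of terms $\Pi(\ell v_{k_1}\overline{v_{k_2}})$ and $\Pi(\bar\ell v_{k_1}v_{k_2})$ with $|k_1-k_2|\ge D^3N/4$. The term $\mathcal R_5$ is quintic in $u$ and has output frequencies at least $D^3N$.

Choose cutoffs $0\le\psi_j\le1$, supported in $B(0,L)$ and smooth at scale $L$, and balls $\Omega_j$ centred at $0$. We require that $\psi_j=1$ on a $cL$-neighbourhood of $\Omega_j$, and that $\Omega_j$ contains a $cL$-neighbourhood of $\operatorname{supp}\psi_{j+1}$. Here $c$ depends on $j_2$. For $j\ge0$ define
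\begin{gather*}
z_j=P_{\le100\lambda}(\psi_jy_j),\qquad H_j=\cL U_j-F(U_j),\\
Y_j=2\im\big(\nabla\bar U_j\cdot\nabla H_j+|U_j|^2\bar U_jH_j\big),\\
a_j(I)=\cF(z_j)+\|\psi_j\,\kappa*Y_j\|_{L^1(I\times\RR^2)},
\end{gather*}
where $\cF$ is taken on $I\subset[0,T]$. The difference $z_j-\psi_jy_j$ is a rapidly decaying tail $O(L^{-n})$, and we ignore it. Every term of $y_j$ contains a factor $P_{>1}u$. So \eqref{hyp} and \eqref{approx} give
\begin{equation}\label{start}
\|z_j(t)\|_2^2\la\delta,\qquad\|z_j(0)\|_2\le L^C\ve,\qquad a_0([0,T])\le L^C .
\end{equation}

\subsection{Space-time bounds}
Fix $j$ and an interval $I$ with $a_j(I)\le\delta$. We drop the index $j$ and write $z$ for $z_j$, so that $z_k$, $k\in\ZZ^2$, are its frequency pieces. Put $\cN=\cN(z)\la\delta$. For $\lambda\le r\la L^{1/2}$ write
\[
[\,\cdot\,]=[\,\cdot\,]_r,\qquad A=\sup_{B(x,r)}|\ell|,\qquad\Theta=\|z(t)\|_\infty,\qquad h=\sum_{|k|\ge10N_*}[z_k].
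\]
All sums over $k$ have $\la1$ terms. Call a triple $(k_1,k_2,k_3)$ \emph{separated} if its diameter is at least $10N_*$ and at least two of its members have modulus at least $10N_*$.

\begin{lemma}\label{bounds}
For every separated triple,
\[
\int_I\!\int_{\Omega_j}\Big(A[\nabla\ell]h^2+A[z_{k_1}][z_{k_2}][z_{k_3}]+\frac1r(A+\Theta)^4h^2\Big)dx\,dt\la\delta^{3/4}\cN .
\]
\end{lemma}

\noindent\textbf{Proof.}
By \eqref{energy} and \eqref{speed}, the density $\psi_j\,\kappa*e(\ell)$ has velocity $O(DN)$ and source
\[
\psi_j\,\kappa*Y_j+\nabla\psi_j\cdot\kappa*\bq(\ell).
\]
Its mass and the $L^1$ norm of its source are $\la\delta$. Lemma \ref{transport}(a) and \eqref{bern} give a probability measure $\mu^0$ on curves of speed $O(DN)$ such that $e(\ell)\,dx\la\delta\mu^0_t$ where $\psi_j=1$. Let $\cE_0$ be its function $\cE$.

The oscillation of $\ell$ on a ball $B$ is at most $C\sup_{y\in B}\int_B|\nabla\ell(y')|\,|y-y'|^{-1}dy'$. Use Bernstein's inequality for $|y-y'|\le1$ and the Cauchy--Schwarz inequality elsewhere. With \eqref{weight}, this gives
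\begin{equation}\label{osc}
\operatorname{osc}_{B(x,r)}\ell\la r[\nabla\ell]_{2r}\la(\delta r\cE_0)^{1/2}.
\end{equation}
The mean of $|\ell|^4$ on $B(x,r)$ is $\la\delta\cE_0/r$. Using these two bounds with radius $2\lambda\cE_0^{-1/3}$, we obtain $|\ell|\la\delta^{1/4}\cE_0^{1/3}$. Hence, by \eqref{osc}, \eqref{weight} and \eqref{approx},
\begin{equation}\label{amp}
A\la\delta^{1/4}\cE_0^{1/3}+(\delta r\cE_0)^{1/2},\qquad A^4\la\delta r\cE_0 .
\end{equation}

Let $|k|\ge N_*$, and let either $w=\nabla\ell$, or $w=z_{k'}$ with $|k-k'|\ge N_*$. In both cases $|w|^2dx\la\delta\mu_t$ where $\psi_j=1$, for a probability measure $\mu$ on curves. In the first case $\mu=\mu^0$. In the second, $\mu$ comes from Lemma \ref{transport}(a) applied to $\kappa*|z_{k'}|^2$, and its curves have velocity $2k'+O(1)$. Since $D$ is large, Proposition \ref{transversal} applies to $z_k$ with both $\mu^0$ and $\mu$.

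Put $g=r^{-2}\mu_t(B(x,r))\lesssim\cE/r$, so that $[w]^2\la\delta g$. By \eqref{amp} and Young's inequality,
\[
A[w]\la\delta^{3/4}\Big(\cE_0^{1/3}\cE^{1/6}(\cE^{-1/3}g)^{1/2}+(\cE_0\cE)^{1/2}\Big)\lesssim\delta^{3/4}\big(\cE_0+\cE+\cE^{-1/3}g\big).
\]
Proposition \ref{transversal} therefore gives
\begin{equation}\label{key}
\int_I\!\int_{\Omega_j}A[w][z_k]^2\la\delta^{3/4}\cN .
\end{equation}
This bounds the first term of the lemma.

In a separated triple, some member is at distance at least $N_*$ from the other two, and those two have modulus at least $N_*$. Indeed, if a member has modulus less than $N_*$, choose it. Otherwise choose the endpoint of a diameter that is farther from the third point. So \eqref{key} also bounds the second term.

For the third term, \eqref{amp} and Proposition \ref{transversal} give $\iint r^{-1}A^4h^2\la\delta\cN$. Proposition \ref{self} gives $\iint\Theta^4h^2\la\cN^3$. \qed

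\subsection{The iterative step}
We keep the assumption $a_j(I)\le\delta$ and estimate $a_{j+1}(I)$. In the pointwise bounds below $x\in\Omega_j$, and the radius $r$ may be multiplied by a constant from one side to the other. This is harmless, since Lemma \ref{bounds} and Proposition \ref{self} hold for all these radii. Means of $|Z|^2$ and $|Z'|^2$ are taken on the largest ball that occurs.

\subsubsection{Recovering $u$ from $z$}
For $M\ge2N$ we have $P_{>M}u=P_{>M}y_j-P_{>M}B_j(u)$. Each term of $P_{>M}B_j(u)$ contains a factor $P_{>M/8}u$, and the other two factors have product $\la\delta^{1/2}$. So
\[
[P_{>M}u]_r\le[P_{>M}z]_r+\delta^{1/4}[P_{>M/8}u]_{2r}.
\]
The same holds for suprema on balls. Iterating $k_0$ times, and using $\delta^{k_0/4}\le\ve$ and the size of $D$, we obtain
\begin{equation}\label{recover}
\sup_{B(x,r)}|u|\la A+\Theta+\ve,\qquad[P_{>M}u]\la h+\ve\quad\text{for }M\ge D^3N/100 .
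\end{equation}
Put $Z=P_{>DN}z$. Near $\Omega_j$, the difference $Z-v=P_{>DN}B_j(u)$ is cubic in $u$. Also $h\la[Z]$.

\subsubsection{The impulse of $z_{j+1}$}
An expression of degree $d\in\{1,3,5\}$ in $u$ with output frequencies at least $D^3N$ has a factor $P_{>D^3N/100}u$ in every term. By \eqref{recover}, its local norm is
\begin{equation}\label{crude}
\la(A+\Theta)^{d-1}h+\ve .
\end{equation}
In particular $[z_{j+1}]\la h+\ve$. Derivatives of $\psi_{j+1}$ contribute $\la L^{-1}h+\ve$ to $[\cL z_{j+1}]$. By \eqref{nf} and \eqref{crude},
\begin{equation}\label{L2}
[\cL z_{j+1}]\la(A+\Theta)^2h+L^{-1}h+\ve .
\end{equation}

To estimate $\cF_r$, replace $v$ by $Z$ in $\Pi F(v)$ and $\mathcal R_3$. This only adds quintic terms covered by \eqref{crude}. Let $m$ be the mean of $|Z|^2$ on the ball, and choose the constant
\[
c=2|\ell(x)|^2+m\in[0,1].
\]
With $x$ fixed, we have
\begin{align*}
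\Pi(F(Z)+2|\ell|^2v)-cy_{j+1}={}&\Pi\big((|Z|^2-m)Z\big)+2\Pi\big((|\ell|^2-|\ell(x)|^2)v\big)\\
&+m\,\Pi B_j(u)-cB_{j+1}(u).
\end{align*}
In the second term only frequencies of $v$ above $D^3N/2$ contribute, and we use \eqref{osc} and \eqref{recover}. The last two terms are $\la(A+\Theta)^4h+\ve$ by \eqref{crude}. In $\mathcal R_3$ we apply \eqref{sup} to one factor. Altogether,
\begin{equation}\label{force}
\begin{aligned}
[\cL z_{j+1}-cz_{j+1}]\la{}&\big[(|Z|^2-m)Z\big]+rA[\nabla\ell]h+rA\sum_{|k_1-k_2|\ge D^3N/4}[z_{k_1}][z_{k_2}]\\
&+(A+\Theta)^4h+L^{-1}h+L\ve .
\end{aligned}
\end{equation}

Multiply \eqref{force} by $r^{-1}(h+\ve)$ and integrate. The first term is bounded by Proposition \ref{self}, since $h\la[Z]$. The next three are bounded by Lemma \ref{bounds}, because all the triples that occur are separated. The term $L^{-1}h$ gives $\la L^{-1}|I|\cN\le\delta\cN$. The terms containing $\ve$ give at most
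\[
L^C(\ve\cN^{1/2}+\ve^2)\le\delta\cN+L^{2C+2}\ve^2 .
\]
The radii $r<\lambda$ reduce to $r=\lambda$. The square of \eqref{L2}, with $r=\lambda$, is also bounded by Lemma \ref{bounds}. Therefore
\begin{equation}\label{stepF}
\cF(z_{j+1})\la\delta^{3/4}\cN+L^C\ve^2 .
\end{equation}

\subsubsection{The source of the low frequency energy}
We have $\kappa*Y_{j+1}=\kappa*P_{\le1}Y_{j+1}$. At each time, the $L^1$ norm of $P_{\le1}Y_{j+1}$ on any ball of radius $L$ is $\la\delta+L^C\ve$. By the decay of $\kappa$, its part outside $\Omega_j$ contributes at most $\delta^2+L^C\ve$ to $a_{j+1}(I)$. On $\Omega_j$ we estimate it pointwise, with $r=\lambda$, omitting errors $O(\lambda^C\ve)$.

Put $N^+=D^4N$ and $P=P_{\le N^+}$. Then $U_{j+1}=\ell+Pv$ and $H_{j+1}=PF(u)-F(Pu)$. The symbol of $H_{j+1}$ vanishes unless some input frequency is at least $N^+/3$. Moreover, in every term of $P_{\le1}Y_{j+1}$ the signed sum of the frequencies is $O(1)$.

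Replace $v$ by $Z$ in the quartic part of $P_{\le1}Y_{j+1}$. All remaining terms then have degree at least six in $u$, and at most twelve. Each has a factor of frequency at least $N^+/9$, hence a second factor of frequency at least $N^+/100$. By \eqref{recover} they are $\la(A+\Theta)^4h^2$.

Put $Z'=PZ$, and write $H^{(d)}$ for the part of $PF(\ell+Z)-F(\ell+Z')$ of degree $d$ in $Z$. We have $H^{(0)}=0$. The quartic terms are of four kinds.
\begin{enumerate}
\item[(i)] The terms with $H^{(1)}=2[P,|\ell|^2]Z+[P,\ell^2]\bar Z$. These commutators involve only input and output frequencies at least $N^+/3$, so they pair only with such frequencies of $Z'$. By \eqref{osc} the result is $\la A[\nabla\ell]h^2$.
\item[(ii)] The term $\nabla\bar\ell\cdot\nabla H^{(2)}$. Both factors $Z$ have frequency at least $N^+/4$, so it is $\la A[\nabla\ell]h^2$.
\item[(iii)] The terms $\nabla\bar Z'\cdot\nabla H^{(2)}$ and $\nabla\bar\ell\cdot\nabla H^{(3)}$. They are $\la\sum A[z_{k_1}][z_{k_2}][z_{k_3}]$, where $|k_1+k_2-k_3|\lesssim DN$ and $\max|k_i|\ge N^+/4$. Such triples are separated.
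\item[(iv)] The term $\im\big(\nabla\bar Z'\cdot\nabla(PF(Z)-F(Z'))\big)$. It vanishes if $|Z|^2$ and $|Z'|^2$ are replaced by their means $m$ and $m'$. So it is
\[
\la\big[(|Z|^2-m)Z\big][Z]+\big[(|Z'|^2-m')Z'\big][Z'].
\]
\end{enumerate}
Lemma \ref{bounds} and Proposition \ref{self} now give
\begin{equation}\label{stepY}
\|\psi_{j+1}\,\kappa*Y_{j+1}\|_{L^1(I\times\RR^2)}\la\delta^{3/4}\cN+\delta^2+L^C\ve .
\end{equation}

All the exponents $C$ above are absolute. Recall that $\cN\la\delta$ and $\ve\le L^{-C_0}$. For $C_0$ large, \eqref{stepF} and \eqref{stepY} prove the following.

\begin{lemma}\label{iteration}
If $a_j(I)\le\delta$, then on $I$
\[
a_{j+1}(I)\le\delta^{3/2},\qquad\cF(z_{j+1})\le\delta^{5/8}\cN(z_j)+L^C\ve^2 .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{limit}}
Write $a_j=a_j([0,T])$. Since $a_j(I)$ is additive and continuous in $I$, we can divide $[0,T]$ into at most $1+a_j/\delta$ intervals on which $a_j(I)\le\delta$. Lemma \ref{iteration} gives
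\[
a_{j+1}\le\delta^{1/2}(\delta+a_j).
\]
Since $a_0\le L^C$, there is $j_1$, depending only on $\sigma$, such that $a_j\le\delta$ for all $j\ge j_1$.

For these $j$, Lemma \ref{iteration} applies on the whole of $[0,T]$. By \eqref{massvar} and \eqref{start},
\[
\cN(z_{j+1})\le\delta^{1/2}\cN(z_j)+L^C\ve^2 .
\]
Take $j_2=j_1+k_0$. Since $\delta^{k_0/2}\le\ve^2$, we get $\cN(z_{j_2})\lesssim L^C\ve^2$. Finally put $\Lambda=DN_{j_2}$. The argument leading to \eqref{recover} gives
\[
|P_{>\Lambda}u(t,0)|\la\|z_{j_2}(t)\|_2+\ve .
\]
After undoing the truncation, this is at most $L^{C_0}\ve$ for a suitable absolute $C_0$. Theorem \ref{limit} follows, and with it Theorem \ref{main}. \qed

\end{document}
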